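\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\f}{\mathbf f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stable minimal surfaces of every genus]{Smooth Jordan curves, boundary branch points and stable minimal surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Hardt and Simon, a smooth Jordan curve in $\RR^3$ determines a bound for the genus of the oriented area minimizing surfaces that it spans. We prove that there is no such bound for stable surfaces. We construct one $C^\infty$ Jordan curve which spans, for every $g\ge0$, a strictly stable orientable minimal surface of genus $g$, immersed up to the boundary. The same curve spans a stable orientable minimal surface of infinite genus and finite area. Its total curvature can be taken arbitrarily close to $4\pi$, and this constant cannot be lowered.

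Each handle is created as a pair of boundary branch points, at a place where two sheets have contact of infinite order. The branch points are then replaced by small halves of Enneper's surface, in a way that preserves strict stability.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{}
Does a smooth curve control the topology of the minimal surfaces that it spans? The answer depends on how nearly the surfaces are required to minimize area.

Throughout this paper a \emph{smooth Jordan curve} $\Gamma$ is a $C^\infty$ embedded circle in $\RR^3$. A compact minimal surface \emph{spanning} $\Gamma$ is a smooth minimal immersion $X:\Sigma\to\RR^3$ of a compact connected surface which maps $\partial\Sigma$ diffeomorphically onto $\Gamma$. Branch points are not allowed, either in the interior or on the boundary. If $\Sigma$ is orientable, with Gauss map $N$, the second variation of area is
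\begin{equation}\label{Q}
Q(u)=\int_\Sigma|\nabla u|^2-|\nabla N|^2u^2,\qquad u\in H^1_0(\Sigma).
\end{equation}
The surface is \emph{stable} if $Q\ge0$, and \emph{strictly stable} if $Q(u)>0$ for all $u\ne0$. A noncompact surface is stable if $Q\ge0$ on functions with compact support in its interior.

\subsubsection{}
For surfaces of least area the answer is yes.

\medskip\noindent
{\bf Theorem A.} \cite{HS} \emph{The oriented area minimizing surfaces bounded by a smooth Jordan curve $\Gamma\subset\RR^3$ are smooth and embedded up to the boundary. Their genus is bounded in terms of $\Gamma$.}
\medskip

This fails for curves which are only rectifiable \cite{Fl}. It also fails for smooth curves in $\RR^4$ with a suitable metric close to the Euclidean one \cite{DDH}.

Minimality of area can be exchanged for a hypothesis on the curve. Morgan \cite{Mo2} proved finiteness theorems for stable hypersurfaces under a convexity assumption on the boundary. Small total curvature is another such hypothesis.

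\medskip\noindent
{\bf Theorem B.} \cite{EWW,Ti} \emph{Let $\Gamma$ have total curvature less than $4\pi$. Then the compact minimal surfaces spanning $\Gamma$ are embedded, and the genus of the orientable ones is bounded in terms of $\Gamma$.}

\subsubsection{}
If nothing is assumed about either the surfaces or the curve, the answer is no. For a boundary with four components this is due to Morgan \cite{Mo1}. For a single curve it is very recent.

\medskip\noindent
{\bf Theorem C.} \cite{Jo} \emph{There is a smooth Jordan curve in $\RR^3$ which spans compact embedded minimal surfaces of unbounded genus.}
\medskip

See also Bernstein and Ketover \cite{BK} for a real analytic curve spanning infinitely many topological types, and \cite{Fam} for a smooth curve bounding a one-parameter family of disks with a boundary branch point.

\subsubsection{}
Theorem C says nothing about stability. Stable surfaces, which model actual soap films, lie between Theorems A and C. Away from the boundary they satisfy the same curvature estimates as minimizers. This leaves the following question:
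\begin{quote}
\emph{Is the genus of the stable orientable minimal surfaces spanning a given smooth Jordan curve bounded?}
\end{quote}
As far as we know it has not been answered. Our main theorem answers it in the negative.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is a smooth Jordan curve $\Gamma\subset\RR^3$, of total curvature less than $4\pi+\epsilon$, with the following properties.
\begin{itemize}
\item[(1)] For every integer $g\ge0$, the curve $\Gamma$ spans a compact, orientable, strictly stable minimal surface of genus $g$.
\item[(2)] There are a point $P\in\Gamma$, a connected orientable surface with boundary $\Sigma_\infty$ of infinite genus, and a stable minimal immersion $X_\infty:\Sigma_\infty\to\RR^3$ of finite area which maps $\partial\Sigma_\infty$ diffeomorphically onto $\Gamma\smallsetminus\{P\}$. It extends continuously, with value $P$, to the one-point compactification of $\Sigma_\infty$.
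\end{itemize}
\end{theorem}

By Theorem B, the constant $4\pi$ cannot be lowered. The surfaces are immersed, and we do not claim that they are embedded.

\subsection{}
We construct the surfaces first, by their Weierstrass data, and obtain $\Gamma$ as the limit of their boundaries. A strictly stable surface survives small changes of its boundary. So it suffices to raise the genus by one, keeping strict stability, while moving the boundary arbitrarily little in a given $C^k$ norm.

\subsubsection{}
Our surfaces have a boundary point at which an interior sheet has contact of infinite order with the boundary sheet (\S\ref{s1}). In \S\ref{s2} we exchange the two sheets along a short segment of the boundary near that point. This creates a handle and two boundary branch points. If the segment has length $\delta$, the data change by less than any power of $\delta$.

In \S\ref{s3} each branch point is replaced by a small half of Enneper's surface. This half surface is bounded by a straight line, which is why the boundary curve hardly changes. However, its Gauss image is a full hemisphere, so it is exactly at the threshold of stability. We use a second parameter to move it to the stable side, and verify stability with an explicit supersolution. Theorem \ref{main} is deduced in \S\ref{s4}.

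\subsubsection{}
Several ingredients come from earlier work. Boundary branch points at which the sheets agree to infinite order were found by Gulliver \cite{Gu}. Inserting handles that accumulate at a boundary point of infinite order contact is the idea of De Lellis, De Philippis and Hirsch \cite{DDH}. Their handles are interior necks in $\RR^4$, and their errors are absorbed into the ambient metric. For half of Enneper's surface see \cite{Wh,Pe}. We use the spinor form of the Weierstrass representation \cite{KS}, and we correct periods by a finite dimensional family of variations, as in \cite{AF}.

\section{Three-sheeted surfaces and their Weierstrass data}\label{s1}

\subsection{The surfaces $\Sigma_S$}

\subsubsection{}
Fix a smooth, closed, locally convex curve $\gamma$ in the complex $x$-plane, shaped like a lima\c con. It runs along $[-1,1]$, and then through the upper half plane from $1$ to $-2$, with $|x|$ increasing at a positive rate in between. It continues along the lower half of the circle $|x|=2$. It returns from $2$ to $-1$ along the mirror image of the upper arc in the imaginary axis. The curve $\gamma$ has total curvature $4\pi$. It has exactly one double point $x_*$, which is transversal.

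Let $U_0$ be the closed convex region bounded by $[-2,1]$ and the first upper arc. Let $U_1$ be its mirror image, and let $L=\{|x|\le2,\ \im x\le0\}$. We call these three sets the \emph{sheets}.

\subsubsection{}
For $S=\{x_0<x_1<\dots<x_{2g}\}\subset(-\frac12,0)$ put
\[
E=[x_0,x_1]\cup[x_2,x_3]\cup\dots\cup[x_{2g},\infty).
\]
In the disjoint union of the sheets, glue $L$ to $U_1$ along $E\cap[-2,2]$, and glue $L$ to $U_0$ along the closure of $[-2,2]\smallsetminus E$. Denote the result by $\Sigma_S$.

All three sheets meet at each $x_j$, with total angle $3\pi$. There we use the local coordinate $y$ given by
\[
x-x_j=y^3/3,\qquad \im y\ge0 .
\]
Elsewhere we use $x$. This makes $\Sigma_S$ a compact connected Riemann surface with smooth boundary. The boundary is a single circle, which $x$ maps onto $\gamma$.

Collapsing $L$ onto $[-2,2]$ retracts $\Sigma_S$ onto $U_0\cup U_1$, a union of two disks meeting in the $2g+1$ points of $S$. So $\Sigma_S$ has genus $g$. Its first homology is generated by the loops which run along $[x_0,x_j]$ in $U_1$ and return in $U_0$.

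Two points of $\Sigma_S$ lie over $x=0$: a boundary point in $U_0$, and an interior point common to $U_1$ and $L$.

\subsection{Functions with a prescribed jump}
A smooth function is \emph{flat} at a point if its Taylor series there is zero. Let $\cA$ be the space of smooth functions on $\{|x|\le3,\ \im x\ge0\}$ which are holomorphic inside. We write $\|\cdot\|_k$ for the $C^k$ norm in the variable $x$. We need the following form of the Borel--Ritt theorem.

\begin{lemma}\label{borel}
Let a formal power series be given at each point of a finite set $Z\subset(-1,1)$. Then some $\varphi\in\cA$ has these Taylor series. If none of the series has a term of degree at most $k$, then $\|\varphi\|_k$ can be taken arbitrarily small.
\end{lemma}

\begin{proof}
For $\xi\in Z$ and $\eta>0$ put $e_{\xi,\eta}=\exp(-\eta(-i(x-\xi))^{-1/2})$. The principal branch of $(-i(x-\xi))^{-1/2}$ has argument in $[-\frac\pi4,\frac\pi4]$. Hence $e_{\xi,\eta}\in\cA$ is flat at $\xi$ and nonzero elsewhere, and
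\[
\Big|\frac{d^j}{dx^j}(1-e_{\xi,\eta})\Big|\le C_j\,\eta\,|x-\xi|^{-j-1/2}.
\]
So $(x-\xi)^n(1-e_{\xi,\eta})$ has Taylor series $(x-\xi)^n$ at $\xi$. For $n\ge1$ it tends to $0$ in $C^{n-1}$ as $\eta\to0$.

Let $\tau_\xi=\prod_{\xi'\ne\xi}e_{\xi',1}$. Let $\sum a_{\xi,n}(x-\xi)^n$ be the given series at $\xi$ divided by the Taylor series of $\tau_\xi$. If the numbers $\eta_n>0$ are small enough, then
\[
\varphi=\sum_{\xi\in Z}\tau_\xi\sum_{n\ge0}a_{\xi,n}(x-\xi)^n(1-e_{\xi,\eta_n})
\]
converges in $C^\infty$ and has the stated properties.
\end{proof}

\begin{definition}
For a function $v$ on $\Sigma_S\smallsetminus S$, let $v^{(0)}$ and $v^{(1)}$ be its restrictions to $U_0$ and $U_1$, regarded as functions of $x$. Its \emph{jump} is $[v]=v^{(1)}-v^{(0)}$.

We say that $v$ is \emph{plain} at $x_j$ if its restrictions to the three sheets are smooth functions of $x$ near $x_j$ and have the same Taylor series there.

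The space $\cM(S)$ consists of the smooth functions $v$ on $\Sigma_S\smallsetminus S$, holomorphic in the interior, such that
\begin{itemize}
\item[(i)] $yv$ is smooth in $y$ at each $x_j$, and
\item[(ii)] $[v]$ is flat at $0$.
\end{itemize}
The subspace $\cP(S)$ consists of those $v$ which are plain at every point of $S$.
\end{definition}

A function which is smooth near $x_j$ away from that point, and is plain at $x_j$, is smooth in $y$ at $x_j$. To see this, subtract its Taylor polynomials in $x$.

For $m\in C_c^\infty(-3,3)$ let
\[
\cC m(x)=\frac1{2\pi i}\int_\RR\frac{m(t)}{t-x}\,dt .
\]
This function is smooth on each closed half plane, and $\|\cC m\|_k\le C_k\|m\|_{k+1}$ there. Its upper boundary value minus its lower boundary value is $m$.

\begin{lemma}\label{jump}
Let $\varphi\in\cA$ be flat on $S$. There is a smooth function $\cK_S\varphi$ on $\Sigma_S$, holomorphic in the interior and plain on $S$, with jump $\varphi$. On each sheet
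\[
\|\cK_S\varphi\|_k\le C_k\|\varphi\|_{k+1},
\]
where $C_k$ does not depend on $S$. If $\varphi$ is also flat at $0$, then $\cK_S\varphi\in\cP(S)$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$. The function $m=\chi1_E\varphi$ is smooth and is flat on $S$. Define $\cK_S\varphi$ to be $-\cC m$ on $U_0$ and on $L$, and to be $\varphi-\cC m$ on $U_1$. The values agree along all glued segments, so the function is holomorphic across them. The other assertions are immediate.
\end{proof}

\begin{lemma}\label{jets}
Given $n$ and polynomials $P_0,\dots,P_{2g}$, there is $v\in\cM(S)$ with $yv=P_j(y)+O(|y|^{n+1})$ at each $x_j$.
\end{lemma}

\begin{proof}
Glue full half planes in place of the sheets, add a point at infinity, and take the double. This gives a closed Riemann surface containing $\Sigma_S$. By Riemann--Roch it carries a meromorphic function $v_0$ with the required expansions, whose only pole outside $S$ is the point at infinity.

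By Lemma \ref{borel}, choose $\varphi\in\cA$ which is flat on $S$ and has the Taylor series of $[v_0]$ at $0$. Since $\cK_S\varphi$ is plain, some polynomial $R(x)$ has the same $n$-jet as $\cK_S\varphi$ at each $x_j$. Take $v=v_0-\cK_S\varphi+R(x)$.
\end{proof}

\subsection{Admissible data}

\subsubsection{}
To a pair $\f=(f,h)\in\cM(S)^2$ we attach the closed form
\begin{equation}\label{W}
dX=\big(f^2dx-\overline{h^2dx},\ 2\re(fh\,dx)\big)
\end{equation}
with values in $\CC\times\RR=\RR^3$. Near $x_j$ put $\psi=y\f$. Since $dx=y^2dy$, the form is given there by the same formula with $(\psi,y)$ in place of $(\f,x)$. So it is smooth on $\Sigma_S$.

A local primitive $X$ is conformal and harmonic, and its metric is $|\f|^4|dx|^2$. Its Gauss map is $h/f$, up to an isometry of the sphere. Hence the potential $V=|\nabla N|^2$ in \eqref{Q} is
\begin{equation}\label{V}
V=\frac{8|\f\wedge\f'|^2}{|\f|^4}\qquad\text{or}\qquad V=\frac{8|\psi\wedge\psi'|^2}{|\psi|^4}
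\end{equation}
in the coordinates $x$ and $y$ respectively. Here $\wedge$ is the determinant on $\CC^2$. The form $Q$ is conformally invariant.

Along the real axis we have $dX=H(\f)\,dx=H(\psi)\,dy$, where
\[
H(f,h)=(f^2-\bar h^2,\ 2\re fh)
\]
is the Hopf map. It satisfies $|H(\f)|=|\f|^2$ and is a submersion away from $0$. Define the \emph{period map}
\begin{equation}\label{Pi}
\Pi(\f)=\Big(\int_{x_0}^{\xi}\big(H(\f^{(1)})-H(\f^{(0)})\big)\,dx\Big)_{\xi=x_1,\dots,x_{2g},0}\in\RR^{3(2g+1)} .
\end{equation}
The integrals converge because $\f=O(|x-x_j|^{-1/3})$.

Suppose that $\Pi(\f)=0$. The first $2g$ entries say that $X$ is single valued. The last says that $X$ takes the same value at the two points over $0$. We normalize $X$ to vanish at the boundary point over $x=1$.

\begin{definition}\label{adm}
A pair $\f\in\cM(S)^2$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\f\ne0$ on $\Sigma_S\smallsetminus S$. Each $x_j$ is either \emph{open}, meaning that $\psi(0)\ne0$, or \emph{closed}, meaning that $\f$ is plain at $x_j$ and $\f(x_j)\ne0$.
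\item[(A2)] $\Pi(\f)=0$, and the real differential $D\Pi(\f)$ maps $\cP(S)^2$ onto $\RR^{3(2g+1)}$.
\item[(A3)] $X$ is injective on $\partial\Sigma_S$.
\item[(A4)] $\mu(\f):=\sup\{\int Vu^2: u\in H^1_0(\Sigma_S),\ \int|\nabla u|^2\le1\}<1$.
\end{itemize}
\end{definition}

By (A1), the map $X$ is an immersion except at the closed points, which are boundary branch points. The Gauss map is smooth on all of $\Sigma_S$, so the supremum in (A4) is attained.

The boundary curve is smooth and regular, with parameter $y$ at an open point and parameter $x$ at a closed point. By (A3) it is a smooth Jordan curve. We parametrize it by $\RR/\mathbb Z$ with constant speed, starting over $x=1$, and denote it by $\Gamma(\f)$.

\emph{If all points of $S$ are open, then $X$ is a strictly stable minimal surface of genus $g$ spanning $\Gamma(\f)$.}

\begin{proposition}[The initial disk]\label{start}
Let $S=\{x_0\}$ and $\epsilon>0$. There is an admissible $\f\in\cM(S)^2$ such that $\Gamma(\f)$ has total curvature less than $4\pi+\epsilon$.
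\end{proposition}

\begin{proof}
Consider the linear map
\[
\varphi\longmapsto\Big(\int_{x_0}^0\varphi\,dx,\ \int_{x_0}^{x_*}\varphi\,dx\Big)\in\CC^2 .
\]
It is onto on the polynomials vanishing at $x_0$ and $0$, by Hermite interpolation applied to a primitive. By Lemma \ref{borel} with $k=0$, it is also onto on the functions in $\cA$ which are flat at $x_0$ and $0$.

The pair $(1,0)$ gives the planar map $X=(x-1,0)$, and $\Pi(1,0)=0$. We have
\[
D\Pi(1,0)(\cK_S\varphi_1,\cK_S\varphi_2)=\Big(2\int_{x_0}^0\varphi_1\,dx,\ 2\re\int_{x_0}^0\varphi_2\,dx\Big),
\]
so (A2) holds for $(1,0)$.

Choose $\varphi$ flat at $x_0$ and $0$, with $\int_{x_0}^0\varphi\,dx=0$ and $\int_{x_0}^{x_*}\varphi\,dx=1$. The implicit function theorem gives, for small real $t$, pairs
\[
\f_t=(1,\,t\cK_S\varphi)+O(t^2)
\]
in a fixed finite dimensional subspace of $\cP(S)^2$, with $\Pi(\f_t)=0$. For small $t$ they satisfy (A1), (A2) and (A4), with $x_0$ closed.

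The horizontal projection of the boundary is $\gamma-1+O(t^2)$ in $C^1$. It therefore has just one double point, whose parameters are within $O(t^2)$ of those of $x_*$. The two heights over this point differ by $2t+O(t^2)$. So (A3) holds for small $t\ne0$. As $t\to0$ the total curvature tends to that of $\gamma$.
\end{proof}

\section{Adding a handle: Regluing and periods}\label{s2}

In this section $S$ and an integer $k\ge2$ are fixed. For small $\delta>0$ put
\[
a=-2\delta,\qquad b=-\delta,\qquad S_\delta=S\cup\{a,b\}.
\]
The surface $\Sigma_{S_\delta}$ has the same sheets as $\Sigma_S$. The only difference is that along $[a,b]$ the sheet $L$ is now glued to $U_0$ and no longer to $U_1$. We compare functions on the two surfaces sheet by sheet. The symbol $O(\delta^\infty)$ means $O(\delta^M)$ for every $M$.

\begin{proposition}\label{handle}
Let $\f\in\cM(S)^2$ be admissible, with all points open. For small $\delta$ there is an admissible $\f_\delta\in\cM(S_\delta)^2$, closed at $a$ and $b$, with the following properties. On each sheet $\f_\delta-\f$ is smooth in $x$, and $\|\f_\delta-\f\|_k=O(\delta^\infty)$. Moreover $\Gamma(\f_\delta)\to\Gamma(\f)$ in $C^k$ as $\delta\to0$.
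\end{proposition}

\subsection{Transplanting functions}

\begin{lemma}\label{transplant}
For $v\in\cM(S)$ there is $v^\delta\in\cM(S_\delta)$, plain at $a$ and $b$, such that on each sheet $v^\delta-v$ is smooth in $x$ and $\|v^\delta-v\|_k=O(\delta^\infty)$. If $v\in\cP(S)$ then $v^\delta\in\cP(S_\delta)$.
\end{lemma}

\begin{proof}
Since $[v]$ is flat at $0$, each of its derivatives is $O(\delta^\infty)$ on $[a,0]$. Consider the Hermite interpolation polynomial which has the $(k+1)$-jets of $[v]$ at $a$ and $b$, and zero $(k+1)$-jets on $S\cup\{0\}$. Its degree is bounded and its nodes are at least $\delta$ apart. So its coefficients are $O(\delta^\infty)$.

Add to it a very small function given by Lemma \ref{borel}. We obtain $\varphi\in\cA$ which is flat on $S\cup\{0\}$, has the Taylor series of $[v]$ at $a$ and $b$, and satisfies $\|\varphi\|_{k+1}=O(\delta^\infty)$.

The function $w=v-\cK_S\varphi$ lies in $\cM(S)$, and $[w]$ is flat at $a$, $b$ and $0$. Thus $m=1_{[a,b]}[w]$ is smooth, and $\|m\|_{k+1}=O(\delta^\infty)$. On all three sheets define
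\[
v^\delta=w+\cC m .
\]
Along $[a,b]$ we have $w|_L=w^{(1)}$. So the value of $v^\delta$ on $U_0$ minus its value on $L$ is $-[w]+m=0$ there. Along the other glued segments $m=0$, and the values still agree. Hence $v^\delta$ is holomorphic inside $\Sigma_{S_\delta}$, and its jump is $[w]$.

It is plain at $a$ and $b$ because $[w]$ and $m$ are flat there. Finally, $v^\delta-v$ is plain on $S$.
\end{proof}

\subsection{Proof of Proposition \ref{handle}}

\subsubsection{The periods}
After an invertible linear change of the target, the period map of $S_\delta$ is $(\Pi',\Pi'')$. Here $\Pi'$ is given by the same formula \eqref{Pi} as the period map of $S$. The map $\Pi''$, with values in $\RR^6$, consists of the integrals of the same integrand over $[a,b]$ and over $[b,0]$.

By (A2) there are $\mathbf v_1,\dots,\mathbf v_{3(2g+1)}\in\cP(S)^2$ which $D\Pi(\f)$ maps to the standard basis. Let $\f^\delta$ and $\mathbf v_i^\delta$ be the transplants given by Lemma \ref{transplant}. Their jumps are $O(\delta^\infty)$ on $[a,0]$.

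We need six more variations. Fix real polynomials $P_1,P_2$ with zero $(k+1)$-jets at $-2,-1,0$, such that
\[
\int_{-2}^{-1}P_1=\int_{-1}^0P_2=1,\qquad \int_{-1}^0P_1=\int_{-2}^{-1}P_2=0 .
\]
By Lemma \ref{borel} there are $\varphi_1,\varphi_2\in\cA$, flat on $S_\delta\cup\{0\}$, with
\[
\Big\|\varphi_\alpha-\delta^{-1}P_\alpha(x/\delta)\prod_{j=0}^{2g}(1-x/x_j)^{k+2}\Big\|_{k+1}\le1 .
\]
On $[a,0]$ we then have $\varphi_\alpha=\delta^{-1}P_\alpha(x/\delta)+O(1)$.

Let $\f(0)\ne0$ be the common value of $\f$ at the two points over $0$. Choose $e_1,e_2,e_3\in\CC^2$ which $DH(\f(0))$ maps to the standard basis of $\RR^3$. Put
\[
\mathbf w_{\alpha l}=(\cK_{S_\delta}\varphi_\alpha)\,e_l\in\cP(S_\delta)^2 .
\]
By Lemma \ref{jump}, $\|\mathbf w_{\alpha l}\|_k=O(\delta^{-d})$ for some fixed $d$.

For real parameters $\lambda=(\lambda_i,\lambda_{\alpha l})$, let $\Phi(\lambda)$ be the value of $(\Pi',\Pi'')$ at
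\begin{equation}\label{ansatz}
\f^\delta+\sum\lambda_i\mathbf v_i^\delta+\sum\lambda_{\alpha l}\mathbf w_{\alpha l}.
\end{equation}
The map $\Phi$ is a quadratic polynomial with coefficients $O(\delta^{-2d})$, and $\Phi(0)=O(\delta^\infty)$.

On $[a,0]$, the derivative of the integrand in the direction $\mathbf w_{\alpha l}$ is
\[
DH(\f^{(1)})(\varphi_\alpha e_l)+O(\delta^\infty)=\delta^{-1}P_\alpha(x/\delta)\,DH(\f(0))e_l+O(1).
\]
Its derivative in the direction $\mathbf v_i^\delta$ is $O(\delta^\infty)$ there. Consequently
\[
D\Phi(0)=\begin{pmatrix}I+O(\delta^\infty)&O(\delta^{-d})\\ O(\delta^\infty)&I+O(\delta)\end{pmatrix},
\qquad D\Phi(0)^{-1}=O(\delta^{-d}).
\]
For small $\delta$, the map $\lambda\mapsto\lambda-D\Phi(0)^{-1}\Phi(\lambda)$ is therefore a contraction of the ball $|\lambda|\le\delta^{3d+1}$. Its fixed point is $O(\delta^\infty)$. At that point $\Phi$ vanishes and $D\Phi$ is invertible.

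Let $\f_\delta$ be the corresponding pair \eqref{ansatz}. It satisfies (A2), and $\|\f_\delta-\f\|_k=O(\delta^\infty)$ on each sheet. Since $|\f|$ has a positive lower bound, (A1) holds too. The points of $S$ remain open, and $a,b$ are closed.

\subsubsection{The boundary}
Outside $[a,b]$ the boundaries of the two surfaces lie on the same sheets. Over $[a,b]$ the old boundary lies on $U_0$ and the new one on $U_1$, but there $[\f]$ is $O(\delta^\infty)$ with all its derivatives. Use the parameter $y$ near the points of $S$, and the parameter $x$ near $[a,0]$. Then the derivative of the new curve converges in $C^k$ to that of the old one. Hence $\Gamma(\f_\delta)\to\Gamma(\f)$ in $C^k$. Embeddings form an open set in $C^1$, so (A3) holds for small $\delta$.

\subsubsection{Stability}
We show that $\limsup_{\delta\to0}\mu(\f_\delta)\le\mu(\f)$, which gives (A4).

Write the potentials $V_\delta$ and $V$ in the coordinate $x$. By \eqref{V}, on each sheet $V_\delta\to V$ pointwise and $V_\delta\le C\operatorname{dist}(x,S)^{-4/3}$. Hence $V_\delta\to V$ in $L^{5/4}$.

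Let $u_\delta$ attain $\mu(\f_\delta)$. Each sheet is a convex domain, and $u_\delta$ vanishes on the curved part of its boundary. So $u_\delta$ is bounded in $H^1$ on each sheet. Any sequence $\delta\to0$ has a subsequence along which, on each sheet, $u_\delta$ converges to some $u$ weakly in $H^1$ and strongly in $L^{10}$, with traces converging in $L^2$.

Since $[a,b]$ shrinks to a point, the traces of $u$ satisfy the gluing and boundary conditions of $\Sigma_S$ almost everywhere. Thus $u\in H^1_0(\Sigma_S)$ and $\int|\nabla u|^2\le1$. By H\"older's inequality,
\[
\mu(\f_\delta)=\int V_\delta u_\delta^2\longrightarrow\int Vu^2\le\mu(\f)
\]
along the subsequence. This proves Proposition \ref{handle}. \qed

\section{Removing the branch points: Enneper's surface and stability}\label{s3}

\begin{proposition}\label{open}
Let $\f\in\cM(S)^2$ be admissible and let $k\ge2$. There are admissible pairs $\f_\nu\in\cM(S)^2$, with all points open, such that $\f_\nu\to\f$ in a finite dimensional subspace of $\cM(S)^2$ and $\Gamma(\f_\nu)\to\Gamma(\f)$ in $C^k$.
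\end{proposition}

The proof occupies this section. We may assume that some point is closed. All closed points are treated at the same time, with the same parameters $c,B\in[0,\frac1{10}]$. At each of them we write
\[
y=re^{i\theta},\qquad \rho=(r^2+B^2)^{1/2}.
\]

\subsection{The deformation}

\subsubsection{}
For $\mathbf z=(z_1,z_2)\in\CC^2$ put $\mathbf z^*=(-i\bar z_2,i\bar z_1)$. This vector is Hermitian orthogonal to $\mathbf z$ and has the same length. A direct expansion gives
\begin{equation}\label{hopf}
H(p\mathbf z+q\mathbf z^*)=(p^2+q^2)H(\mathbf z)\qquad\text{for } p,q\in\RR .
\end{equation}
If $T(s)$ is a polynomial with values in $\CC^2$, let $T^*$ be the polynomial with $T^*(s)=T(s)^*$ for real $s$. Our local model is
\begin{equation}\label{model}
\begin{gathered}
p=y,\qquad q=cy^2-B,\qquad s(y)=\int_0^y(p^2+q^2)\,dy,\\
\Psi_{T,c,B}(y)=p\,T(s(y))+q\,T^*(s(y)).
\end{gathered}
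\end{equation}
By \eqref{hopf}, for real $y$ we have
\begin{equation}\label{same}
H(\Psi_{T,c,B})\,dy=H(T(s))\,ds .
\end{equation}
So the boundary curve of the model does not depend on $c$ and $B$. When $T$ is constant, $c=0$ and $B>0$, the model is half of Enneper's surface.

\subsubsection{}
Put $n=5k+2$. Choose $\mathbf v_i\in\cP(S)^2$ which $D\Pi(\f)$ maps to a basis, and let $\f_\lambda=\f+\sum\lambda_i\mathbf v_i$. At a closed point $x_j$ the pair $\f_\lambda$ is plain. Let $T=T_{j,\lambda}$ be its Taylor polynomial of degree $n$ in $x-x_j$. Then
\[
y\f_\lambda=\Psi_{T,0,0}+O(r^{n+1}).
\]

By Lemma \ref{jets} we may fix a linear map which sends $n$-jets at the closed points to elements of $\cM(S)^2$ realizing them. Apply it to the jets of $\Psi_{T,c,B}-\Psi_{T,0,0}$, and add the result to $\f_\lambda$. We get pairs in a fixed finite dimensional subspace of $\cM(S)^2$. They depend smoothly on $(\lambda,c,B)$ and equal $\f_\lambda$ when $c=B=0$.

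By the implicit function theorem, their periods vanish for a smooth choice $\lambda=\lambda(c,B)$ with $\lambda(0,0)=0$. Call the resulting pair $\f_{c,B}$. It satisfies (A2) for small $c,B$. At each closed point of $\f$,
\begin{equation}\label{rem}
\psi=y\f_{c,B}=\Psi_{T,c,B}+R ,
\end{equation}
where $R$ has zero $n$-jet at $y=0$ and is bounded in every $C^m$ norm. In what follows $c$ and $B$ are small, and the constants $C$ do not depend on them.

\subsection{The boundary curve and the potential}

\begin{lemma}\label{curve}
As $(c,B)\to0$, the boundary curve of $\f_{c,B}$, parametrized with constant speed, converges to $\Gamma(\f)$ in $C^k$.
\end{lemma}

\begin{proof}
Away from the closed points this is clear. Near a closed point use the parameter $s$, which equals $x-x_j$ when $c=B=0$. By \eqref{same} and \eqref{rem},
\[
\frac{dX}{ds}=H(T(s))+\frac{\omega(y)}{s'(y)},
\]
where $\omega$ has zero $n$-jet at $0$ and is bounded in $C^{n+1}$. The first term converges smoothly.

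For $m\le k$, the $m$-th derivative of the second term with respect to $s$ is a sum of terms $\omega^{(i)}/(s')^l$ with bounded coefficients, where $i\le m$ and $l\le2m+1$. For real $y$ we have $s'\ge y^2$. Hence this derivative is at most
\[
C|y|^{\,n+1-m-2(2m+1)}\le C|y|\le C|s|^{1/3}.
\]
It is thus uniformly small near $s=0$. It converges uniformly away from $s=0$, and the lemma follows.
\end{proof}

Let $G=q/p=cy-B/y$. Let
\[
V_{\rm mod}=\frac{8|G'|^2}{(1+|G|^2)^2}=\frac{8|cy^2+B|^2}{W^2},\qquad W=|p|^2+|q|^2,
\]
be the potential of the model when $T$ is constant. We have
\begin{equation}\label{Wform}
W=r^2+c^2r^4-2cBr^2\cos2\theta+B^2 .
\end{equation}
For $r\le\frac12$ it follows that $\frac12\rho^2\le W\le2\rho^2$. Also $W\ge|p|^2=r^2$.

\begin{lemma}\label{pot}
There are $r_0\in(0,\frac12]$ and $C_0$ such that, for small $c$ and small $B>0$, we have $\psi\ne0$ and
\[
V\le V_{\rm mod}+C_0(B+r^2)\qquad\text{for } r\le r_0 .
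\]
\end{lemma}

\begin{proof}
The matrix with columns $T(0)$ and $T^*(0)$ is a nonzero multiple of a unitary matrix. Multiplying $\psi$ by its inverse does not change $V$. After doing so we have $\psi=(p,q)+e$. Since
\[
|(p,q)|\le C\rho,\qquad |(p,q)'|\le C,\qquad |s'|\le C\rho^2,\qquad |s|\le C\rho^3,
\]
the error satisfies $|e|\le C\rho^4$ and $|e'|\le C\rho^3$. Therefore
\[
|\psi|^2=W\,(1+O(\rho^3)),\qquad \psi\wedge\psi'=cy^2+B+O(\rho^4).
\]
In particular $\psi\ne0$ when $\rho$ is small.

Now $V_{\rm mod}^{1/2}\le C(B+r^2)/\rho^2\le C/\rho$. So \eqref{V} gives $V^{1/2}\le V_{\rm mod}^{1/2}+C\rho^2$. Squaring, we find
\[
V\le V_{\rm mod}+C\rho^2V_{\rm mod}^{1/2}+C\rho^4\le V_{\rm mod}+C_0(B+r^2).\qedhere
\]
\end{proof}

By these two lemmas, $\f_{c,B}$ satisfies (A1)--(A3) for small $c$ and small $B>0$, and all its points are open. It remains to obtain (A4).

\subsection{Stability near a former branch point}
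Decrease $r_0$ so that $32C_0r_0^4\le1$ and the half disks $D=\{r<r_0\}$ about the closed points are disjoint. The next lemma is where $c>0$ is needed.

\begin{lemma}\label{inner}
Fix a small $c>0$ and $r_1\in(0,r_0)$. If $B>0$ is small enough, then every smooth $u$ with compact support in the interior of $D$ satisfies
\[
Q(u)\ge\frac1{32}\int_{r_1<r<r_0}\frac{u^2}{r^2}.
\]
\end{lemma}

\begin{proof}
The function
\[
J=\frac{\im G}{1+|G|^2}=\frac{(cr^2+B)\,r\sin\theta}{W}
\]
is positive in the interior of $D$. It is half of a coordinate of the map $G$ into the unit sphere, so $\Delta J+V_{\rm mod}J=0$. Put
\[
\Lambda=\frac{r\,\partial_rJ}{J},\qquad t=\frac{cr^2}{cr^2+B}.
\]
From \eqref{Wform} we get $r\partial_rW=2W+2c^2r^4-2B^2$. Moreover
\[
\frac{c^2r^4}{W}\le c^2r^2=c(cr^2+B)\,t\le\frac t{10}.
\]
Hence
\begin{equation}\label{Lam}
\frac{1+\Lambda}2=t+\frac{B^2-c^2r^4}{W}\ge\frac9{10}\,t+\frac{B^2}{2\rho^2}.
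\end{equation}

Our supersolution is $w=J\,(r^2+r_1^2)^{-1/2}$. The product rule gives
\begin{equation}\label{super}
-\frac{\Delta w+V_{\rm mod}w}{w}=\frac1{r^2+r_1^2}\Big(2(1+\Lambda)-\frac{3r^2}{r^2+r_1^2}\Big).
\end{equation}
Assume $B\le cr_1^2$, so that $t\ge r^2/(r^2+r_1^2)$. By \eqref{Lam}, the bracket in \eqref{super} is at least $\frac12(t+B^2/\rho^2)$.

If $r^2\ge B^{3/2}$, then $t\ge\frac c2\sqrt B$. If $r^2\le B^{3/2}$, then $B^2/\rho^2\ge\frac12\sqrt B$. So $t+B^2/\rho^2$ is at least $\frac c2\sqrt B$, and it is also at least $r^2/(r^2+r_1^2)$. Averaging these two bounds and using $r^2+r_1^2\le1$, we obtain
\[
-\frac{\Delta w+V_{\rm mod}w}{w}\ge\frac{c\sqrt B}8+\frac{r^2}{4(r^2+r_1^2)^2}.
\]
For small $B$ the first term exceeds $C_0B$. Half of the second term is at least $r^2/(32r_0^4)\ge C_0r^2$. By Lemma \ref{pot},
\[
-\frac{\Delta w+Vw}{w}\ge\frac{r^2}{8(r^2+r_1^2)^2}.
\]
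The right side is nonnegative, and it is at least $1/(32r^2)$ for $r\ge r_1$. The lemma now follows from the standard identity (cf.\ \cite{FS})
\[
Q(u)=\int w^2\Big|\nabla\frac uw\Big|^2-\int\frac{\Delta w+Vw}{w}\,u^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{open}}
Write $Q_{c,B}$ for the form \eqref{Q} of $\f_{c,B}$. We choose first $c$, then $r_1$, and finally $B$.

\subsubsection{}
For $B=0$, formula \eqref{rem} shows that $\f_{c,0}$ is smooth in $y$ at each closed point of $\f$. As $c\to0$ it converges smoothly to $\f$ there, and $\f$ does not vanish. So the Gauss maps converge smoothly on $\Sigma_S$. Since $\f$ satisfies (A4), we can fix an arbitrarily small $c>0$ and some $\kappa>0$ with
\[
Q_{c,0}(u)\ge2\kappa\int|\nabla u|^2\qquad\text{for all }u\in H^1_0(\Sigma_S).
\]
We may assume that $\kappa\le\frac1{32}$.

\subsubsection{}
Choose smooth functions $\chi_1,\chi_2$ on $\Sigma_S$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1$ is supported in the half disks $D$ and equals $1$ for $r\le r_1$. Take them to be the cosine and the sine of a slowly varying function of $\log r$. If $r_1$ is small enough, we can then arrange that
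\[
|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\frac\kappa{2r^2}.
\]
These gradients are supported in the union $\Omega$ of the half annuli $r_1\le r\le r_0$.

\subsubsection{}
As $B\to0$, the potential of $\f_{c,B}$ converges to that of $\f_{c,0}$ uniformly outside the half disks $r<r_1$. Let $u$ be smooth, with compact support in the interior of $\Sigma_S$. By the Poincar\'e inequality, for $B$ small independently of $u$,
\[
Q_{c,B}(\chi_2u)\ge\kappa\int|\nabla(\chi_2u)|^2\ge\kappa\int_\Omega\frac{\chi_2^2u^2}{r^2}.
\]
The second step is Wirtinger's inequality in $\theta\in[0,\pi]$. Lemma \ref{inner} applies to $\chi_1u$. Therefore
\begin{align*}
Q_{c,B}(u)&=Q_{c,B}(\chi_1u)+Q_{c,B}(\chi_2u)-\int\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)u^2\\
&\ge\frac\kappa2\int_\Omega\frac{u^2}{r^2}.
\end{align*}
By density this holds on $H^1_0(\Sigma_S)$. A first Dirichlet eigenfunction of $Q_{c,B}$ is positive in the interior, so the first eigenvalue is positive. This is (A4).

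Since $c$ and $B$ can be taken arbitrarily small, Proposition \ref{open} follows from Lemma \ref{curve}. \qed

\section{Passage to the limit}\label{s4}

\subsection{The induction}
We recall that strictly stable surfaces persist.

\begin{lemma}\label{persist}
Let $X:\Sigma\to\RR^3$ be a compact, orientable, strictly stable minimal surface spanning $\Gamma$. Then every smooth curve sufficiently close to $\Gamma$ in $C^3$ spans a strictly stable minimal immersion of $\Sigma$.
\end{lemma}

\begin{proof}
Extend the displacement of the boundary to a smooth map $Y:\Sigma\to\RR^3$ which is small in $C^{2,\alpha}$. Consider the mean curvature of $X+Y+uN$, where $u\in C^{2,\alpha}$ vanishes on $\partial\Sigma$. At $(Y,u)=(0,0)$ its derivative in $u$ is the Jacobi operator, which is invertible. The implicit function theorem gives a small solution $u$, and $u$ is smooth by elliptic regularity. Being an immersion and being strictly stable are open conditions in $C^2$.
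\end{proof}

\subsubsection{}
We construct sets $S_g=\{x_0,\dots,x_{2g}\}$ and admissible pairs $\f_g\in\cM(S_g)^2$ with all points open. Write $\Sigma_g$, $X_g$ and $\Gamma_g$ for the surface, the immersion and the boundary curve. Each $\Gamma_g$ will have total curvature less than $4\pi+\epsilon$. Propositions \ref{start} and \ref{open} provide $\f_0$.

Let $K_g$ be the part of $\Sigma_g$ over $|x|\ge\frac12|x_{2g}|$. It is obtained by deleting an interior disk and a boundary half disk, so it has genus $g$. Fix a smooth metric on it.

Given $\f_g$, choose $\eta_g>0$ with the following properties.
\begin{itemize}
\item[(a)] Every smooth curve within $\eta_g$ of $\Gamma_g$ in $C^3$ is a Jordan curve of total curvature less than $4\pi+\epsilon$, and spans a strictly stable minimal immersion of $\Sigma_g$.
\item[(b)] Every map within $\eta_g$ of $X_g$ in $C^1(K_g)$ is an immersion.
\item[(c)] $\eta_g\le\frac12\eta_{g-1}$ if $g\ge1$.
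\end{itemize}
Apply Proposition \ref{handle} with $k=g+3$ and a very small $\delta<\frac18|x_{2g}|$. Then apply Proposition \ref{open}. This gives $\f_{g+1}$, with $x_{2g+1}=-2\delta$ and $x_{2g+2}=-\delta$. The set $K_g$ is naturally contained in $K_{g+1}$.

By \eqref{W} and the two propositions, we can make each of the following less than $\frac14\eta_g$:
\begin{itemize}
\item the $C^{g+3}$ norm of $\Gamma_{g+1}-\Gamma_g$;
\item the $C^{g+1}$ norm of $X_{g+1}-X_g$ on each of $K_0,\dots,K_g$;
\item the supremum of $|X_{g+1}-X_g|$ on each of the three sheets.
\end{itemize}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{}
The curves $\Gamma_g$ converge in $C^\infty$ to a curve $\Gamma$. For every $g$, the $C^3$ distance from $\Gamma$ to $\Gamma_g$ is at most $\frac12\eta_g$. By (a), $\Gamma$ is a smooth Jordan curve of total curvature less than $4\pi+\epsilon$, and statement (1) holds.

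\subsubsection{}
The points $x_j$ increase to $0$. Glue the three sheets as in \S\ref{s1}, using
\[
E=[0,\infty)\cup\bigcup_{j\ge0}[x_{2j},x_{2j+1}],
\]
and delete the origin from each sheet. The result is the connected orientable surface $\Sigma_\infty=\bigcup K_g$, which has infinite genus.

The maps $X_g$ converge smoothly on compact subsets of $\Sigma_\infty$ to a conformal harmonic map $X_\infty$. It is an immersion by (b). A test function with compact support is also a test function on $\Sigma_g$ for large $g$, so $X_\infty$ is stable. The first variation formula gives
\[
\operatorname{Area}(X_g)\le\tfrac12\operatorname{Length}(\Gamma_g)\max|\Gamma_g| .
\]
The right side is bounded, so $X_\infty$ has finite area.

The convergence is uniform on each closed sheet. By the last entry of \eqref{Pi}, each $X_g$ has the same value at the origins of all three sheets. So $X_\infty$ extends continuously to the one-point compactification of $\Sigma_\infty$, with some value $P$. Since $P$ is a limit of points of the curves $\Gamma_g$, it lies on $\Gamma$.

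Finally, $\partial\Sigma_\infty$ is an open arc, and $X_\infty$ immerses it into $\Gamma$. Both of its ends tend to $P$, and its length is at most that of $\Gamma$ by Fatou's lemma. Hence it is mapped diffeomorphically onto $\Gamma\smallsetminus\{P\}$. This proves statement (2). \qed

\subsection{Further remarks}

\subsubsection{}
By Gauss--Bonnet, the surface of genus $g$ in Theorem \ref{main} has total absolute curvature at least $2\pi(2g-1)-4\pi-\epsilon$, while its area is bounded independently of $g$. So stable orientable immersions satisfy no curvature estimate up to the boundary in terms of the boundary curve and the area, not even an integral one.

\subsubsection{\bf Question}
Lemma \ref{transplant} needs two distinct sheets with contact of infinite order at a boundary point. This cannot happen along a real analytic boundary. \emph{Is the genus of the stable orientable minimal surfaces spanning a real analytic Jordan curve in $\RR^3$ bounded?}

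\end{document}
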